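\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\C}{{\mathcal C}}

\begin{document}

\title{Bounds on symplectic rational blowdowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the rational ball $B_{p,q}$ embeds symplectically in a closed 4-manifold whose symplectic class is a positive multiple of the canonical class $K$, then the linear plumbing it replaces has at most $6K^2+2$ spheres. There is no hypothesis on $b^+$, and the bound is attained for $K^2=1,2,3$. For an arbitrary symplectic form on a manifold that is not rational or ruled, the bound holds after flips and blowdowns, apart from logarithmic transforms. We deduce that a finite list of chains accounts for every exotic $\CP^2\# m\CPbar$, $m\leq 8$, obtained by blowing down symplectic chains in a rational surface. We also obtain an explicit bound for T-singularities on stable surfaces, including rational ones.
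\end{abstract}

\maketitle

\section{Introduction}

The rational blowdown \cite{FS}, \cite{park1} is one of the main sources of small exotic 4-manifolds (\cite{LP}, \cite{park2}, \cite{SS}). One finds chains of symplectic spheres in a blowup of $\CP^2$ and replaces their neighborhoods by rational balls. Symington \cite{sym} proved that the result is symplectic, and Gay and Mark \cite{GM} obtained this as a case of a general surgery along convex plumbings. These results allow any of infinitely many chains to be used. In this paper we ask which chains can actually be needed to produce a manifold with given $K^2$, and we show that in general type the answer is a finite and explicit list.

For coprime integers $p>q>0$, write
\[
\frac{p^2}{pq-1}=b_1-\cfrac{1}{b_2-\cfrac{1}{\cdots-\cfrac{1}{b_\ell}}},\qquad b_i\geq 2,
\]
and call $\ell=\ell(p,q)$ the {\em length}. A {\em Wahl chain} in a symplectic 4-manifold $Y$ is a linear configuration of symplectic spheres $C_1,\ldots,C_\ell$, meeting orthogonally, with $C_i^2=-b_i$. Its {\em rational blowdown} $X$ is obtained by replacing a convex neighborhood of the chain by the rational ball $B_{p,q}$, the Milnor fiber of the $\Q$-Gorenstein smoothing of the singularity $\frac{1}{p^2}(1,pq-1)$. We say that $B_{p,q}$ {\em embeds symplectically} in $X$ if some neighborhood of its Lagrangian skeleton, a pinwheel, does so. In that case the operation can be reversed, giving the {\em rational blowup} $Y$ of $X$ (\cite{ES2}, \cite{kh1}). Closed manifolds are assumed connected, and we identify homology with cohomology by Poincar\'e duality.

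\begin{theorem}\label{T:Main}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $[\omega]=\lambda K_X$ for some $\lambda>0$. If $B_{p,q}$ embeds symplectically in $X$, then
\[
\ell(p,q)\leq 6K_X^2+2 .
\]
Equality occurs for each of $K_X^2=1,2,3$. If the rational blowup is not a rational surface, for instance if $b^+(X)>1$, then $\ell(p,q)\leq 4K_X^2+1$.
\end{theorem}

There are finitely many chains of each length. In terms of the Fibonacci numbers, $f_1=f_2=1$, the theorem gives $p\leq f_{6K_X^2+4}$.

Let us compare this with what was known. The problem of bounding such embeddings was taken up by Khodorovskiy \cite{kh2}, for $q=1$ and $b^+>1$. Evans and Smith \cite{ES2} then proved $\ell\leq 4K^2+7$ for surfaces of general type with $b^+>1$. Their argument uses the holomorphic representative of the canonical class, so it does not apply to exotic rational surfaces. The algebraic theory has the same gap. Alexeev's boundedness theorem \cite{alexeev} gives a bound on the singularities of a stable surface in terms of $K^2$, but not an explicit one. Following Lee \cite{lee}, Rana and Urz\'ua \cite{RU} found the optimal bound $\ell\leq 4K^2+1$ for a surface with one T-singularity whose resolution is not rational; see \cite{FRU} for several singularities. When the resolution is rational, their estimate involves the degree of the image of the chain in a minimal model, which is not controlled by $K^2$. As far as we know, Theorem~\ref{T:Main} is the first bound for symplectic embeddings that covers all manifolds with $b^+=1$. The equality cases show that $4K^2+1$ is false in that generality. The sign of $\lambda$ matters, since infinitely many $B_{p,q}$ embed in $\CP^2$ \cite{ES1}.

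Some condition on $[\omega]$ is needed as well: Evans and Urz\'ua \cite{EU} used antiflips to embed balls of unbounded length in one surface of general type, with a non-canonical symplectic form. Our second theorem says that long chains can always be removed by going in the opposite direction, with one classical exception. An {\em exceptional sphere} is an embedded symplectic sphere of square $-1$. Call a Wahl chain of length $\ell\geq 2$ {\em logarithmic} if some exceptional sphere meets $C_1$ and $C_\ell$ once each, positively and transversely, and is otherwise disjoint from the chain. Such a cycle of spheres is a blowup of a nodal sphere of square zero, and its rational blowdown is a logarithmic transform (\cite{FS}, \cite{park1}).

\begin{theorem}\label{T:Reduce}
Let $X$ be the rational blowdown of a closed symplectic 4-manifold $Y$ along disjoint Wahl chains, and suppose that $X$ is not diffeomorphic to a rational or ruled surface. Then there is a manifold $Y'$, obtained from $Y$ by symplectic blowups and blowdowns, and a possibly empty collection of disjoint Wahl chains in $Y'$ with the following properties.
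\begin{itemize}
\item The rational blowdown $X'$ of $Y'$ is minimal, and $X$ is diffeomorphic to $X'\# n\CPbar$ for some $n\geq 0$.
\item Each chain either has length at most $6K_{X'}^2+2$, or is logarithmic once the other chains have been blown down.
\end{itemize}
The logarithmic case does not occur if $b^+(X)=1$ and $K_{X'}^2>0$.
\end{theorem}

For the construction of small exotic manifolds this has the following consequence.

\begin{cor}\label{C:exotic}
There is a constant $N$ with the following property. Suppose that $X$ is homeomorphic but not diffeomorphic to $\CP^2\# m\CPbar$, with $m\leq 8$, and is the rational blowdown of a symplectic rational surface along disjoint Wahl chains. Then $X$ is diffeomorphic to such a blowdown in which every chain has length at most $56$ and the rational surface has $b_2\leq N$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{T:Reduce}. Since $1\leq K_{X'}^2\leq 9$, each chain in $Y'$ has length at most $56$, and so has $p\leq f_{58}$. It remains to bound the number of chains. If a prime $r$ divides $p$, then $H_1(\partial B_{p,q};\Z/r)\to H_1(B_{p,q};\Z/r)$ is an isomorphism. Hence the intersection form on $H_2(B_{p,q};\Z/r)\cong\Z/r$ is nondegenerate. Disjoint balls with $r\mid p$ therefore give independent classes in $H_2(X';\Z/r)$, so there are at most $9$ of them. Only primes $r\leq f_{58}$ occur. Thus $b_2(Y'\# n\CPbar)$ is bounded independently of $X$.
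\end{proof}

We also get the missing case of the algebraic problem. Recall that a {\em T-singularity} is a rational double point or a cyclic quotient $\frac{1}{dp^2}(1,dpq-1)$ \cite{KSB}. The minimal resolution of the latter has $\ell(p,q)+d-1$ exceptional curves.

\begin{cor}\label{C:stable}
Let $W$ be a normal projective surface with only T-singularities and with $K_W$ ample. Then every singularity $\frac{1}{dp^2}(1,dpq-1)$ of $W$ satisfies $\ell(p,q)\leq 6K_W^2+2$.
\end{cor}

\begin{proof}
Choose an orbifold K\"ahler form in the class $K_W$. Replace a small convex neighborhood of each singular point by a rescaled Milnor fiber of its $\Q$-Gorenstein smoothing. On these Milnor fibers the symplectic form is exact and the canonical class is torsion, and their boundaries are rational homology spheres. So the resulting symplectic manifold $X$ has $[\omega]=K_X$ and $K_X^2=K_W^2$. The Milnor fiber of $\frac{1}{dp^2}(1,dpq-1)$ is $\{xy=\prod_{j=1}^d(z^p-c_j)\}/(\Z/p)$. Taking $c_1$ much smaller than the other $c_j$ shows that it contains $B_{p,q}$. Now apply Theorem~\ref{T:Main}.
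\end{proof}

Here $W$ may be rational, may have any number of singular points, and need not be smoothable.

Both theorems rest on a statement about a single chain. There is an orthogonal splitting $H^2(Y;\Q)=H^2(X;\Q)\oplus\langle C_1,\ldots,C_\ell\rangle$, under which $K_X$ becomes the class
\begin{equation}\label{Pdef}
P=K_Y+\sum_i(1-\alpha_i)C_i .
\end{equation}
The numbers $\alpha_i$ are determined by $P\cdot C_i=0$, and they satisfy $0<\alpha_i<1$ and $\alpha_1+\alpha_\ell=1$. Theorem~\ref{chainthm} below says that a chain exceeding our bounds is either logarithmic or met by an exceptional sphere on which $P$ is negative.

\begin{proof}[Proof of Theorem \ref{T:Main}]
The symplectic class of the rational blowup $Y$ is $[\omega_Y]=\lambda P-\sum\epsilon_iC_i$. Since the $C_i$ have positive area and a negative definite intersection matrix, each $\epsilon_i$ is nonnegative. We have $P^2=K_X^2>0$ and $P\cdot[\omega_Y]>0$. If $E$ is an exceptional sphere with $E\cdot C_i\geq 0$ for all $i$, then
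\[
\lambda P\cdot E=[\omega_Y]\cdot E+\sum_i\epsilon_i\,C_i\cdot E>0.
\]
This excludes alternative (a) of Theorem~\ref{chainthm}. It also excludes (b), since the sphere joining the ends of a logarithmic chain has $P\cdot E=1-\alpha_1-\alpha_\ell=0$. Alternative (c) gives both inequalities. For equality, apply the construction in the proof of Corollary~\ref{C:stable} to the surfaces of Theorem~\ref{sharpthm}.
\end{proof}

Theorem~\ref{T:Reduce} is proved in Section~\ref{S:flips}, and the extremal examples are built in Section~\ref{S:sharp}.

\subsection*{Additional remarks} The main idea is to replace the canonical class of $Y$ by the adjoint class $2K_Y+\sum C_i$. Wall crossing gives this class a holomorphic representative even when $Y$ is rational, and its square is $4K_X^2+1-\ell$. A long chain therefore forces it to have a large negative part, which we can determine completely. The use of $2K+C$ for rational curves in rational surfaces goes back to Coolidge and to Kumar and Murthy \cite{KM}, and Palka \cite{palka} developed the minimal model program for $K+\frac12C$ to study cuspidal curves. The configurations that appear in the negative part are among the ``long diagrams'' of \cite{RU}. The flips of Section~\ref{S:flips} are due to Mori \cite{mori} and to Hacking, Tevelev and Urz\'ua \cite{HTU}.

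We do not know the best bound for $4\leq K^2\leq 9$. We also treat only linear plumbings. It would be interesting to have a similar bound for the three-legged plumbings in \cite{GM}, for the other graphs with rational homology disk smoothings (now classified, see \cite{BPSS}), and for the non-algebraic blowdowns of \cite{BPS}.

\section{Adjoint Classes}

We begin with the arithmetic of Wahl chains. They are generated from $(4)$ by reversal and by the operation
\[
(b_1,\ldots,b_\ell)\mapsto(2,b_1,\ldots,b_{\ell-1},b_\ell+1);
\]
see \cite{KSB}. By induction $\sum(b_i-2)=\ell+1$. The equations $P\cdot C_i=0$ read
\begin{equation}\label{recur}
b_i\alpha_i=\alpha_{i-1}+\alpha_{i+1},\qquad \alpha_0=\alpha_{\ell+1}=1 .
\end{equation}
Their solution is $\alpha_i=\delta_i/p$ with $p=\delta_1+\delta_\ell$. Here $\delta_1=1$ for the chain $(4)$, and the operation above replaces $(\delta_1,\ldots,\delta_\ell)$ by $(\delta_1+\delta_\ell,\delta_1,\ldots,\delta_\ell)$. This gives the properties of $\alpha_i$ quoted in the introduction, and the bound $p\leq f_{\ell+2}$.

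If $\ell\geq 2$ then exactly one end sphere has square $-2$, and we number the chain so that this is $C_1$. Let $s$ be the number of initial $2$'s, and call $C_1,\ldots,C_s$ the {\em twig}. The chain has one of the two forms
\begin{equation}\label{forms}
(\underbrace{2,\ldots,2}_{s},s+4)\qquad\mbox{or}\qquad(\underbrace{2,\ldots,2}_{s},b_{s+1},\ldots,b_{\ell-1},s+2),
\end{equation}
where in the second form $\ell\geq s+2$ and $b_{s+1}\geq 3$. We have $\delta_i\leq\delta_\ell$ for $i>s$, while $\delta_s=\delta_{s+1}+\delta_\ell$ and $p=\delta_{s+1}+(s+1)\delta_\ell$. It follows that
\begin{equation}\label{alphas}
\alpha_i\leq\alpha_\ell\ \mbox{ for } i>s,\qquad \frac{1}{s+2}\leq\alpha_\ell<\frac12,\qquad \alpha_s\leq\frac{2}{s+2}.
\end{equation}
The largest $\alpha_i$ is $\alpha_1$. The chain $(4)$ has no twig, and has $\alpha_1=\frac12$.

Now let $\C$ be a union of disjoint Wahl chains in a closed symplectic 4-manifold $(Y,\omega)$, and write $K=K_Y$. Fix a compatible almost complex structure $J$ that makes the spheres of $\C$ holomorphic and is generic subject to this condition. A {\em curve} will mean an irreducible $J$-holomorphic curve. Distinct curves intersect nonnegatively. A curve $\Gamma\not\subset\C$ of geometric genus $g$ has nonnegative index, so $K\cdot\Gamma\leq g-1$. By the adjunction formula, either $\Gamma^2\geq 0$ or $\Gamma$ is an exceptional sphere.

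A class in $H_2(Y;\R)$ is {\em effective} if it is a nonnegative linear combination of curves, {\em pseudoeffective} if it is a limit of effective classes, and {\em nef} if it pairs nonnegatively with every curve. A nef class pairs nonnegatively with every pseudoeffective class. When $b^+(Y)=1$, the {\em forward cone} consists of the classes of positive square and positive area; any two classes in its closure pair nonnegatively. We use the following consequences of Seiberg--Witten theory and of Taubes' existence theorem \cite{taubes}. They hold for every compatible $J$.
\begin{enumerate}
\item[A.] If $b^+(Y)>1$, then $K$ is effective \cite{taubes}.
\item[B.] If $b^+(Y)=1$, then every rational class in the forward cone is effective \cite{LL2}.
\item[C.] If $Y$ is a rational surface and $A$ is an integral class with $A^2\geq K\cdot A$, then $A$ or $K-A$ is effective. This is the wall crossing formula for $b_1=0$ (\cite{LL1}, \cite{LL2}).
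\item[D.] A minimal symplectic 4-manifold that is not rational or ruled has $K^2\geq 0$ and $K\cdot[\omega]\geq 0$ (\cite{liu}, \cite{OO}, \cite{taubes}).
\end{enumerate}
Classes of exceptional spheres are effective, by Gromov compactness. Hence A, B and D show that {\em $K$ is pseudoeffective whenever $Y$ is not rational or ruled}.

The next two lemmas let us carry out a Zariski decomposition in homology, without blowing down $J$.

\begin{lemma}\label{projlemma}
Let $\Gamma_1,\ldots,\Gamma_n$ be curves with negative definite intersection matrix, and let $A\mapsto A^*$ be the orthogonal projection onto the complement of their span. Let $\Gamma$ be any other curve.
\begin{itemize}
\item The class $\Gamma^*$ is effective, and it is nef if $(\Gamma^*)^2\geq 0$.
\item If $A$ is pseudoeffective then so is $A^*$, and $A^*\cdot\Gamma<0$ implies $(\Gamma^*)^2<0$.
\end{itemize}
\end{lemma}

\begin{proof}
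The inverse of the matrix $(-\Gamma_i\cdot\Gamma_j)$ has nonnegative entries, so $\Gamma^*=\Gamma+\sum c_i\Gamma_i$ with $c_i\geq 0$. This class is orthogonal to the $\Gamma_i$, and its product with $\Gamma$ is $(\Gamma^*)^2$. This proves the first statement, and shows that projection preserves pseudoeffective classes. The last assertion follows from $A^*\cdot\Gamma=A\cdot\Gamma^*$.
\end{proof}

Note that $(\Gamma^*)^2<0$ says exactly that $\Gamma,\Gamma_1,\ldots,\Gamma_n$ have negative definite intersection matrix.

\begin{lemma}\label{twiglemma}
Suppose that a holomorphic exceptional sphere $E$, together with some of the twigs of $\C$, has negative definite intersection matrix. Then $E$ has total intersection number at most $1$ with these twigs, and can meet a twig only in its first or last sphere.
\end{lemma}

\begin{proof}
If $E\cdot D\geq 2$ for a sphere $D$ in a twig, then $(E+D)^2>0$. If $E$ meets two such spheres $D$ and $D'$, then $(2E+D+D')^2\geq 0$. If $E$ meets $C_i$ with $1<i<s$, then $(2E+C_{i-1}+2C_i+C_{i+1})^2\geq 0$.
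\end{proof}

\begin{theorem}\label{chainthm}
Let $C_1,\ldots,C_\ell$ be a Wahl chain in a closed symplectic 4-manifold $(Y,\omega)$, let $P$ be given by \eqref{Pdef}, and put $k=P^2$. Suppose that $k\geq 0$ and $P\cdot[\omega]\geq 0$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is an exceptional sphere $E$ with $P\cdot E<0$ and $E\cdot C_i\geq 0$ for all $i$.
\item[(b)] The chain is logarithmic.
\item[(c)] We have $\ell\leq 6k+2$, and $\ell\leq 4k+1$ if $Y$ is not a rational surface.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\ell\geq 2$ and that (a) and (b) fail. Choose $J$ as above, and set
\[
C=\sum_i C_i,\qquad L=2K+C.
\]
Since (a) fails and the coefficients $1-\alpha_i$ are less than $1$, every holomorphic exceptional sphere $E$ satisfies
\begin{equation}\label{twice}
C\cdot E\geq 2,\quad\mbox{that is,}\quad L\cdot E\geq 0 .
\end{equation}
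The rational blowdown lowers the Euler characteristic by $\ell$ and raises the signature by $\ell$, so $K^2=k-\ell$. Also $K\cdot C=\sum(b_i-2)=\ell+1$, and $C^2=-2-K\cdot C=-\ell-3$. Therefore
\begin{equation}\label{Lsquare}
L^2=4k+1-\ell,\qquad L^2-K\cdot L=2k .
\end{equation}
On the chain we have
\[
L\cdot C_1=-1,\qquad L\cdot C_i=b_i-2\quad(1<i<\ell),\qquad L\cdot C_\ell=b_\ell-3 .
\]
By \eqref{forms}, $L\cdot C_{s+1}\geq 1$ and $L\cdot C_i\geq 0$ for all $i>1$.

\medskip
{\em Step 1: $L$ is pseudoeffective.} This is clear if $Y$ is not rational or ruled. If $Y$ is rational, then $K-L=-P-\sum\alpha_iC_i$ has negative area, so $L$ is effective by \eqref{Lsquare} and fact C.

The remaining case, that $Y$ is a possibly blown up ruled surface over a base of positive genus, cannot occur. Indeed, the fiber class $F$ would lie in the closed forward cone and satisfy $K\cdot F=-2$ \cite{LL1}. It is orthogonal to every sphere, so $P\cdot F=-2$. But $P$ also lies in the closed forward cone.

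\medskip
{\em Step 2: projection away from the twig.} The projection of $L$ orthogonal to $C_1,\ldots,C_s$ is the pseudoeffective class
\[
M_0=L-\sum_{i=1}^s\Bigl(1-\frac{i}{s+1}\Bigr)C_i,\qquad M_0^2=L^2+\frac{s}{s+1}.
\]
We have $M_0\cdot C_{s+1}=L\cdot C_{s+1}-\frac{1}{s+1}>0$, so $M_0\cdot C_i\geq 0$ for all $i$. If $M_0$ is nef then $M_0^2\geq 0$. The integer $L^2$ is then nonnegative, so $\ell\leq 4k+1$ and we are done.

Suppose instead that $M_0\cdot E<0$ for some curve $E$. By Lemma~\ref{projlemma}, $E$ and the twig have negative definite intersection matrix. In particular $E$ is an exceptional sphere. Since
\[
0>M_0\cdot E=-2+\sum_{i\leq s}\frac{i}{s+1}\,C_i\cdot E+\sum_{i>s}C_i\cdot E,
\]
the last sum is at most $1$. Now \eqref{twice} and Lemma~\ref{twiglemma} show that $C\cdot E=2$. More precisely, $E$ meets the twig once, in $C_1$ or $C_s$, and it meets one sphere $C_j$ with $j>s$. As the chain is not logarithmic, we are in one of two cases:
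\begin{enumerate}
\item[I.] $E$ meets $C_s$, and $s\geq 2$.
\item[II.] $E$ meets $C_1$, and $s<j<\ell$.
\end{enumerate}

\medskip
{\em Step 3: projection away from the twig and $E$.} List the spheres of the twig in order as $D_1,\ldots,D_s$, starting with the one that meets $E$. The classes
\[
e_0=E,\qquad e_t=E+D_1+\cdots+D_t\quad(1\leq t\leq s)
\]
are pairwise orthogonal and satisfy $e_t^2=K\cdot e_t=-1$. So the projection orthogonal to $E$ and the twig is $A^*=A+\sum_t(A\cdot e_t)e_t$. Let $R=\{s\}$ in case I and $R=\{1,\ldots,s\}$ in case II. Then $L\cdot e_t=-1$ for $t\in R$, and $L\cdot e_t=0$ otherwise. The pseudoeffective class $M=L^*=L-\sum_{t\in R}e_t$ therefore satisfies
\begin{equation}\label{Msquare}
\ell=4k+1+|R|-M^2,\qquad M^2-K\cdot M=2k .
\end{equation}

We claim that $M$ is nef. Suppose that $M\cdot\Gamma<0$ for a curve $\Gamma$. Then $\Gamma$ is neither $E$ nor a sphere of the twig, and Lemma~\ref{projlemma} gives
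\begin{equation}\label{negative}
\Gamma^2+\sum_{t=0}^s(\Gamma\cdot e_t)^2\leq -1 .
\end{equation}
Thus $\Gamma$ is an exceptional sphere or some $C_i$ with $i>s$. We check that $M\cdot\Gamma\geq 0$ in each case.
\begin{itemize}
\item If $\Gamma$ is exceptional, then \eqref{negative} makes it orthogonal to every $e_t$. So $M\cdot\Gamma=L\cdot\Gamma\geq 0$ by \eqref{twice}.
\item If $i\neq s+1,j$, then $M\cdot C_i=L\cdot C_i\geq 0$.
\item If $i=s+1\neq j$, then $M\cdot C_i=L\cdot C_{s+1}-1\geq 0$.
\item If $i=j<\ell$, then $C_j\cdot e_0=1$ and $0\notin R$. So \eqref{negative} gives $\sum_{t\in R}C_j\cdot e_t\leq b_j-2=L\cdot C_j$.
\item If $i=j=\ell$, then we are in case I. For the two forms in \eqref{forms}, $M\cdot C_\ell$ equals $(s+1)-2$ and $(s-1)-1$ respectively. Both are nonnegative because $s\geq 2$.
\end{itemize}
This proves the claim, and hence $M^2\geq 0$. If $Y$ is not rational then $K\cdot M\geq 0$ as well, so $M^2\geq 2k$.

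In case I we conclude from \eqref{Msquare} that $\ell\leq 4k+2$. If $Y$ is not rational we get $3\leq\ell\leq 2k+2$, so $k\geq 1$ and $\ell\leq 4k+1$. Thus (c) holds.

\medskip
{\em Step 4: the length of the twig in case II.} The spheres in
\[
Z=E+C_1+\cdots+C_j
\]
form a cycle, so $Z\cdot(K+Z)=0$. The class $K+Z$ is pseudoeffective. For $Y$ rational this follows from fact C, since $-Z$ has negative area; otherwise $K$ itself is pseudoeffective.

The sphere $C_\ell$ is disjoint from $E$ and the twig, so $M\cdot C_\ell=s-1$. Using $M^2=M\cdot L$ and $M\cdot E=0$, we find
\[
2k=M\cdot(K+C)=M\cdot(K+Z)+\sum_{i>j}M\cdot C_i\geq M\cdot(K+Z)+s-1 .
\]
Since $|R|=s$, substituting in \eqref{Msquare} gives
\begin{equation}\label{final}
\ell\leq 6k+2-M^2-M\cdot(K+Z)\leq 6k+2 .
\end{equation}

Finally suppose that $Y$ is not rational. Then \eqref{final} gives $\ell\leq 4k+2-M\cdot Z$, so it suffices to exclude $M\cdot Z=0$. In that event $M\cdot C_i=0$ for all $i\leq j$. We have $Z\cdot e_t=1$ for every $t$, so $Z^*=Z+\sum_{t=0}^se_t$. This is an effective class supported on the cycle, and it is orthogonal to $E$ and the twig. For $s<i\leq j$,
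\[
Z^*\cdot C_i=2-b_i+\sum_{t=0}^se_t\cdot C_i=E\cdot C_i-M\cdot C_i\geq 0 .
\]
Hence $Z^*$ is nef. On the other hand $L\cdot Z=K\cdot Z$, because $C\cdot Z=Z^2=-K\cdot Z$. Therefore
\[
K\cdot Z^*=L\cdot Z-(s+1)=M\cdot Z-1=-1,
\]
which is impossible since $K$ is pseudoeffective.
\end{proof}

\section{Flips}\label{S:flips}

We now remove the hypothesis on the symplectic class. Let $\C\subset Y$ be a union of disjoint Wahl chains whose rational blowdown $X$ is not rational or ruled, and choose $J$ as before. Define $P$ by \eqref{Pdef}, summing over all spheres of $\C$. We will modify $(Y,\C)$ until $P$ is nef.

We need inflation relative to $\C$, in the following simple form (compare \cite{LU}, \cite{MO}).

\begin{lemma}\label{inflate}
Let $A$ be effective and nef. For arbitrarily large $t$ there is a symplectic form $\omega_t$ on $Y$, deformation equivalent to $\omega$ and in the class $[\omega]+tA$, for which $\C$ is isotopic to a union of disjoint Wahl chains.
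\end{lemma}

\begin{proof}
Write $A=\sum c_i\Sigma_i$ with $c_i\geq 0$, where the curves $\Sigma_i$ include the spheres of $\C$. After a perturbation, and after smoothing self-intersections, the $\Sigma_i$ are embedded symplectic surfaces meeting in positive transverse double points. A small isotopy makes these intersections orthogonal \cite{gompf}.

Let $\Sigma$ be one of these surfaces, with area form $\beta$, area $a$ and square $\sigma$. Let $\theta$ be a connection form of period $1$ on its normal circle bundle, with $d\theta=-(\sigma/a)\beta$. A neighborhood of $\Sigma$ is the product of this bundle with $\{0\leq\rho<\epsilon\}$, with the circles at $\rho=0$ collapsed and with the form $\beta+d(\rho\theta)$. After a small isotopy the other surfaces meet it in fibers. If $\tau\geq 0$ and $a+\tau\sigma>0$, we may extend the interval and collapse at $\rho=-\tau$ instead. This adds $\tau\Sigma$ to the symplectic class, and all the surfaces remain symplectic and orthogonal.

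For small $h>0$ we can do this to each $\Sigma_i$ in turn, with $\tau=hc_i$. The total effect is to add $hA$. No area has decreased, since $A$ is nef, so the procedure can be repeated indefinitely with the same $h$.
\end{proof}

\begin{lemma}\label{shape}
Let $E$ be a curve with $P\cdot E<0$. Then $E$ is an exceptional sphere and $E\cup\C$ is negative definite. Moreover, either $E$ has total intersection number at most $1$ with $\C$, or it has total intersection number $2$ and joins end spheres of two different chains.
\end{lemma}

\begin{proof}
Let $E^*$ be the projection of $E$ orthogonal to $\C$. If $(E^*)^2\geq 0$ then $E^*$ is effective and nef. Inflating along it and blowing down $\C$ gives symplectic forms on $X$ whose product with the canonical class is $P\cdot[\omega]+tP\cdot E$. This is negative for large $t$, contradicting the assumption that $X$ is not rational or ruled. So $E\cup\C$ is negative definite, and $E$ is exceptional.

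The inequality $P\cdot E<0$ says that the numbers $1-\alpha$, summed with multiplicity over the intersections of $E$ with $\C$, total less than $1$. Suppose that the total intersection number is at least $2$. Then $E$ meets a sphere with $\alpha>\frac12$, which lies in a twig by \eqref{alphas}. By Lemma~\ref{twiglemma} and the last inequality in \eqref{alphas}, it is the first sphere $C_1$ of its chain $C_1,\ldots,C_\ell$, and $E$ has no other intersection with any twig.

Each remaining intersection contributes at least $\frac12$, so there is exactly one. Say it is with a sphere $C'_j$, of square $-b'_j$. Then
\[
\alpha'_j>1-\alpha_1=\alpha_\ell\geq\frac{1}{s+2},
\]
so by \eqref{alphas} the sphere $C'_j$ belongs to a different chain $C'_1,\ldots,C'_{\ell'}$. Its projection orthogonal to $E,C_1,\ldots,C_s$ has square $s+1-b'_j$, which must be negative. Hence $b'_j\alpha'_j>1$. If $1<j<\ell'$, then since $C'_j$ is not in a twig, \eqref{recur} and \eqref{alphas} give
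\[
b'_j\alpha'_j=\alpha'_{j-1}+\alpha'_{j+1}\leq\alpha'_1+\alpha'_{\ell'}=1 .
\]
So $C'_j$ is an end sphere.
\end{proof}

The configurations in this lemma have algebraic models. Suppose that $E$ meets $\C$. Let $U$ be a complex surface that is a neighborhood of a configuration of rational curves, with the same graph as $E$ and the chains it meets. Contracting the chains gives a surface $W$ with one or two Wahl singularities $\frac{1}{p^2}(1,pq-1)$. Contracting $E$ as well gives $f:W\to S$, where $S$ is a cyclic quotient singularity or is smooth. We have $K_W\cdot E=P\cdot E<0$. The surface $W$ has a $\Q$-Gorenstein smoothing, which blows down to a deformation of $S$. This is an extremal neighborhood of type $k1A$ or $k2A$, and one of the following holds (\cite{mori}, \cite{HTU}; see also the account in \cite[Section 2]{urzua}).
\begin{itemize}
\item {\em Divisorial contraction.} The surface $W^+=S$ has at worst a Wahl singularity, and its deformation is a $\Q$-Gorenstein smoothing. The general fiber for $W$ is the blowup at one point of the general fiber for $W^+$.
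\item {\em Flip.} There is a partial resolution $f^+:W^+\to S$ with only Wahl singularities, whose exceptional curve $E^+$ is irreducible and has $K_{W^+}\cdot E^+>0$. A $\Q$-Gorenstein smoothing of $W^+$ blows down to the same deformation of $S$, and the general fibers of the three families are isomorphic.
\end{itemize}
In both cases the families are identified away from the exceptional sets, in particular near the boundary.

For termination we use a standard count. A quotient singularity has only finitely many exceptional divisors of negative discrepancy. Let $\nu(\C)$ be the total number of these over the Wahl singularities corresponding to the chains of $\C$.

\begin{lemma}\label{fliplemma}
If $P$ is not nef, there is a union of disjoint Wahl chains $\C^+$ in a manifold $Y^+$, obtained from $Y$ by symplectic blowups and blowdowns, whose rational blowdown $X^+$ satisfies one of the following:
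\begin{itemize}
\item $X$ is diffeomorphic to $X^+\#\CPbar$, or
\item $X$ is diffeomorphic to $X^+$ and $\nu(\C^+)<\nu(\C)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $E$ as in Lemma~\ref{shape}. If $E$ misses $\C$, blow it down. Otherwise let $U^+$ be the minimal resolution of $W^+$.

The surface $U$ maps to the minimal resolution of $S$ by contracting $E$, which leaves a linear chain, and then contracting $(-1)$-curves in that chain. In the divisorial case the result is $U^+$. In the case of a flip,
\begin{equation}\label{discrep}
K_W=f^*K_S+cE,\qquad K_{W^+}=(f^+)^*K_S-c^+E^+,\qquad c,c^+>0 .
\end{equation}
So every exceptional curve of $U^+\to S$ has negative discrepancy over $S$. Blowing up a smooth point of the exceptional chain would create a curve of positive discrepancy. Hence $U^+$ is obtained from the minimal resolution of $S$ by repeatedly blowing up nodes.

Each of these steps either blows down a $(-1)$-sphere meeting at most two other spheres, or blows up a node. Each can be performed on the symplectic configuration in $Y$, keeping the spheres symplectic and orthogonal, and smoothly it is the same operation as in $U$. This defines $Y^+$. Let $\C^+$ consist of the untouched chains together with those resolving the singularities of $W^+$.

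The general fiber of a $\Q$-Gorenstein smoothing of $W$ or $W^+$ is the rational blowdown of $U$ or $U^+$. There is no ambiguity in the gluing, because diffeomorphisms of $\partial B_{p,q}$ extend over $B_{p,q}$ (\cite{FS}, \cite{park1}). Thus $X$ and $X^+$ are obtained by attaching the two general fibers to the same exterior. This gives the asserted diffeomorphisms.

For a flip, \eqref{discrep} shows that the discrepancy of any divisor over $W$ is at most its discrepancy over $W^+$. The divisor $E^+$ has discrepancy at most $-c^+$ over $W$, and $0$ over $W^+$. So $\nu$ strictly decreases.
\end{proof}

\begin{lemma}\label{neflemma}
Suppose that $P$ is nef, and let $Y_1$ be the rational blowdown of $Y$ along some of the chains of $\C$. Then $P\cdot e\geq 0$ for the class $e$ of any exceptional sphere in $Y_1$.
\end{lemma}

\begin{proof}
Regard $e$ as a rational class in $Y$, orthogonal to the chains that were blown down. Let $A$ be effective and nef. Blowing down the forms $\omega_t$ of Lemma~\ref{inflate} gives symplectic forms on $Y_1$, all with the same rational canonical class. A class that is represented by a smooth sphere of square $-1$, and on which the canonical class takes the value $-1$, is represented by a symplectic sphere (\cite{li}, \cite{LL2}). Thus $([\omega]+tA)\cdot e>0$ for arbitrarily large $t$, and $A\cdot e\geq 0$.

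If $b^+>1$ then $P$ is effective by fact A, and we take $A=P$. If $b^+=1$, then by fact B the nef class $P$ pairs nonnegatively with the forward cone, so it lies in the closure of that cone. Let $\omega'$ be a rational symplectic form taming $J$. For rational $\epsilon>0$ the class $A=P+\epsilon[\omega']$ is nef, and it is effective by fact B. Now let $\epsilon\to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Reduce}]
Apply Lemma~\ref{fliplemma} repeatedly, choosing a new $J$ each time. The rational blowdown never becomes rational or ruled, and the pair $(b_2(X),\nu(\C))$ decreases lexicographically. So we arrive at $(Y',\C')$ with $P$ nef, and $X$ is diffeomorphic to a blowup of its rational blowdown $X'$.

Lemma~\ref{neflemma}, applied to all the chains, shows that $X'$ contains no exceptional sphere. By fact D, the class $P=K_{X'}$ has nonnegative square and nonnegative area. Now fix one chain and let $Y_1$ be the blowdown of the others. Theorem~\ref{chainthm} applies to this chain in $Y_1$ with $k=K_{X'}^2$, and Lemma~\ref{neflemma} excludes alternative (a). So the chain is logarithmic or has length at most $6K_{X'}^2+2$.

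If $E$ joins the ends of a logarithmic chain, put $F=E+\sum\alpha_iC_i$. This class is nonzero because it has positive area. By \eqref{recur} it is orthogonal to every $C_i$, and $F\cdot E=P\cdot E=0$ since $\alpha_1+\alpha_\ell=1$. Thus $F^2=P\cdot F=0$. When $b^+=1$ and $P^2>0$ this is impossible.
\end{proof}

\section{Extremal Examples}\label{S:sharp}

Equality in \eqref{final} requires $s=2k+1$ and $M^2=0$. This suggests looking for a rational surface on which $M$ is a multiple of the fiber of a ruling.

\begin{theorem}\label{sharpthm}
For $k=1,2,3$ there is a rational projective surface $W$ with $K_W$ ample and $K_W^2=k$, whose only singularity other than rational double points is the Wahl singularity with chain
\begin{equation}\label{extremal}
(\underbrace{2,\ldots,2}_{2k+1},\,3,\,\underbrace{2,\ldots,2}_{4k-2},\,4k+3,\,2k+3).
\end{equation}
This chain has length $6k+2$.
\end{theorem}

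To see that \eqref{extremal} is a Wahl chain, start from the chain $(2,\ldots,2,4k+3)$ of length $4k$. Add one $2$ on the right and then $2k+1$ on the left, raising the opposite end each time. This also gives $\delta_{\ell-1}=1$, $\delta_\ell=4k+1$ and $p=8k^2+14k+2$. The three rational balls are $B_{24,5}$, $B_{62,9}$ and $B_{116,13}$.

\begin{proof}
On $\CP^1\times\CP^1$, with coordinates $(x,y)$, let $F$ and $H$ be the classes of $\{x=\mbox{const}\}$ and $\{y=\mbox{const}\}$. We first construct a fiber $F_1$ in the class $F$, a smooth rational curve $Q$ in the class $2H+F$, and an irreducible rational curve $T$ in the class $2H+(k+2)F$, such that:
\begin{itemize}
\item $Q$ and $T$ meet $F_1$ in the same two distinct points $u$ and $v$.
\item $Q$ and $T$ have intersection multiplicity $2k-1$ at each of $u$ and $v$, and multiplicity $1$ at $8-2k$ further points.
\end{itemize}

Let $\Sigma$ be an elliptic curve with a point $\eta$ of order $2$. Let $t,w:\Sigma\to\CP^1$ be the quotients by $z\mapsto -z$ and $z\mapsto\eta-z$. The quotient by the group of order $4$ generated by these involutions can be written as $\phi\circ t=\psi\circ w$, where $\phi$ and $\psi$ have degree $2$. The map $(t,w)$ embeds $\Sigma$ as the curve $\{\phi(t)=\psi(w)\}$ of bidegree $(2,2)$.

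Choose points $a,r_1,\ldots,r_{8-2k}$ of $\Sigma$, generic subject to the condition $\sum r_i=-(4k-2)a$. Since $8-2k\geq 2$, they lie in distinct free orbits of the group. The divisor
\[
(2k-1)\,[a]+(2k-1)\,[a+\eta]+\sum_i\,[r_i]
\]
has degree $2k+6$ and sum $\eta$, so it belongs to the linear system of ${\mathcal O}(k+2,1)|_\Sigma$. As $H^1({\mathcal O}(k,-1))=0$, it is cut out by a curve of degree $k+2$ in $t$ and degree $1$ in $w$. This curve contains no line $\{t=\mbox{const}\}$, because the divisor contains no pair $[z]+[-z]$. It is therefore the graph $w=g(t)$ of a rational function of degree $k+2$.

Let $Q=\{x=\psi(y)\}$, let $T$ be the image of $t\mapsto(\phi(t),g(t))$, and let $F_1=\{x=\phi(t(a))\}$. The two values of $t$ over $F_1$ are $t(a)$ and $t(a+\eta)$. They map to the two distinct points of $Q\cap F_1$, so the parametrization of $T$ is birational. The intersections of $T$ with $Q$ correspond, with multiplicities, to those of the graph of $g$ with $\Sigma$. This gives both required properties.

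The curve $T$ has arithmetic genus $k+1$ and $T\cdot F=2$. So it has $k+1$ double points, possibly infinitely near, and none lies on $Q\cup F_1$. Now blow up as follows.
\begin{enumerate}
\item Blow up the $k+1$ double points of $T$.
\item At each of $u$ and $v$, blow up $2k-1$ times to separate $T$ from $Q$. Then blow up the point where $T$ meets the last exceptional curve.
\item Blow up all but one of the remaining $8-2k$ points of $T\cap Q$.
\end{enumerate}
At this stage $F_1$ and the $2(2k-1)$ curves used to separate $T$ from $Q$ form a chain of $4k-1$ spheres of square $-2$. The curve $Q$ closes this chain into a cycle, and $T$ meets the cycle once, on $Q$.
\begin{enumerate}\setcounter{enumi}{3}
\item Blow up one of the two nodes of the cycle on $Q$. Then blow up the intersection of $Q$ with the newest exceptional curve, $2k+1$ more times. Call the last exceptional curve $E$.
\end{enumerate}
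In the resulting surface $Y$ we have
\begin{eqnarray*}
Q^2&=&4-(4k-2)-(7-2k)-(2k+2)\;=\;-(4k+3),\\
T^2&=&4(k+2)-4(k+1)-4k-(7-2k)\;=\;-(2k+3).
\end{eqnarray*}
Removing $E$ from the enlarged cycle and adding $T$ leaves a chain $C_1,\ldots,C_\ell$ of type \eqref{extremal}, with $s=2k+1$, $C_{\ell-1}=Q$ and $C_\ell=T$. The curve $E$ joins $C_1$ to $C_{\ell-1}$. There were $5k+10$ blowups, so
\[
P^2=8-(5k+10)+(6k+2)=k .
\]

It remains to check positivity. On $\CP^1\times\CP^1$ we have $2K+F_1+Q+T=kF$. Each blowup in (1)--(3) is either at a double point of the configuration, with the exceptional curve left out, or at a triple point, with the exceptional curve added. In both cases the class $2K+C$ pulls back. Keeping track of (4), we find that on $Y$
\[
2K+C=kF+sE+\sum_{i\leq s}(s+1-i)C_i .
\]
Since $2P=2K+C+\sum(1-2\alpha_i)C_i$, it follows from \eqref{alphas} that $2P$ is the sum of $kF$ and a combination of $E$ and all the $C_i$ with positive coefficients. Moreover $P\cdot C_i=0$ and $P\cdot E=\alpha_\ell-\alpha_{\ell-1}=4k/p>0$.

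Thus $P$ is nef, and any curve $\Gamma$ outside the chain with $P\cdot\Gamma=0$ is disjoint from the chain. Such a curve has $K\cdot\Gamma=0$, and it has negative square by the Hodge index theorem, so it is a $(-2)$-curve. These curves form a negative definite configuration. Contracting them and the chain gives a projective surface $W$ with the stated singularities. Its canonical class pulls back to $P$, and is ample by the Nakai--Moishezon criterion.
\end{proof}

\end{document}
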